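\documentclass[12pt]{amsart}
\usepackage{amssymb,times,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\tN}{\widetilde N}

\begin{document}

\title{Recursion operators and smooth orbit equivalence of geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the geodesic flow of a closed negatively curved manifold of dimension at least three is $C^1$ orbit
equivalent to another geodesic flow, then the two flows are $C^1$ conjugate after a constant rescaling of time.
In particular the marked length spectra are proportional. This was known for surfaces, and in higher dimensions when
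the Anosov splitting is of class $C^1$. We need no pinching and no regularity of the splitting. The result follows
from a uniqueness theorem for invariant two-forms, which we prove by combining their recursion operators with
a maximum principle on the sphere at infinity.
\end{abstract}

\maketitle

\section{Introduction}

Two negatively curved metrics on the same closed manifold always have orbit equivalent geodesic flows, but the
equivalence is usually no more than a H\"older homeomorphism. It is an old question what happens when it is
differentiable. A $C^1$ orbit equivalence is free to change the time along each orbit, so there is no
evident reason for it to remember the lengths of closed geodesics. For surfaces, Ghys~\cite{Ghys} found that it does
remember them, up to a common factor. In this paper we prove this in all higher dimensions.

The question is one about pairs of two-forms. The geodesic flow preserves the differential $\omega$ of the Liouville
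form, and a $C^1$ orbit equivalence with another geodesic flow provides a second invariant form $\eta$, which is
continuous and exact. One has to show that the two are proportional. Hamenst\"adt~\cite{Ham} proved that every
continuous invariant exact two-form is a multiple of $\omega$, provided that the Anosov splitting is $C^1$. This
hypothesis holds for strictly $\frac14$-pinched metrics~\cite{HP}, but fails in general; see~\cite{Has}. For Anosov
diffeomorphisms the corresponding uniqueness statement was proved by Fang~\cite{Fang} in the algebraic case. It has
recently been conjectured in general, and studied under the name symplecto-rigidity, by Gogolev and Rodriguez
Hertz~\cite{GRH}.

Following Bande and Kotschick~\cite{BK}, we describe the pair $(\omega,\eta)$ by its recursion operator $A$, defined on
the contact distribution by
\begin{equation}\label{eq:A}
i_Y\eta \ = \ i_{AY}\omega \ .
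\end{equation}
The idea of~\cite{BK} is that an algebraic condition on $A$, holding at every point, turns the closed forms $\eta-s\omega$
into a global geometric structure. There the condition $A^2=\pm Id$ is imposed, and one looks at the degenerate members of
this pencil. Here the dynamics forces the spectrum of $A$ to be constant, and we look at the other members. All
but finitely many of them are symplectic transversely to the flow, including those far outside the segment joining
$\omega$ to $\eta$. We shall see that this is too much symplectic geometry for the sphere at infinity to accommodate,
unless the two length spectra are proportional.

In Section~\ref{s:rec} we discuss the recursion operator. In Section~\ref{s:max} we attach to two stable leaves a
function on the twice punctured sphere at infinity, and show that for a non-degenerate form this function obeys a maximum
principle. This is the step that replaces the differentiability of the splitting. In Section~\ref{s:unique} we deduce
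that $\omega$ is, up to scale, the only continuous invariant exact two-form that changes sign when geodesics are reversed.
Section~\ref{s:orbit} contains the main result, Theorem~\ref{t:orbit} on orbit equivalences, and its consequences. We end
by explaining what remains open for forms of the opposite parity, which do not arise from orbit equivalences of geodesic flows.

\section{Recursion operators of invariant two-forms}\label{s:rec}

Throughout, $N$ is a closed connected smooth Riemannian manifold of negative sectional curvature and of dimension $n\geq 3$.
We write $\varphi_t$ for the geodesic flow on the unit tangent bundle $SN$, $X$ for its generator, $\alpha$ for the Liouville
form, and $\omega=d\alpha$. The flow is Anosov and has a dense orbit. We have
$$
TSN \ = \ \R X\oplus D \ , \qquad D \ = \ \ker\alpha \ = \ E^s\oplus E^u \ ,
$$
where the stable and unstable bundles are continuous of rank $n-1$, and $\omega$ is non-degenerate on $D$. The flip
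$\iota(v)=-v$ reverses the flow and satisfies $\iota^*\alpha=-\alpha$.

Exterior derivatives of continuous forms are taken in the sense of distributions. If $\theta$ and $d\theta$ are both
continuous, then mollification in charts gives smooth forms $\theta_k$ with $\theta_k\to\theta$ and $d\theta_k\to d\theta$
uniformly. Therefore Stokes's theorem holds for $\theta$ on $C^1$ chains.

\begin{definition}
A one-form $\theta$ on $SN$ is called admissible if $\theta$ and $d\theta$ are continuous and $i_Xd\theta=0$. It is called
non-degenerate if, in addition, $d\theta$ is non-degenerate on $D$ at every point.
\end{definition}

For an admissible $\theta$ the form $\eta=d\theta$ is invariant under the flow, by Cartan's formula. Any continuous invariant
two-form $\eta$ vanishes on $E^s\oplus\R X$ and on $E^u\oplus\R X$. Indeed, $\eta(Y,Z)=\eta(D\varphi_tY,D\varphi_tZ)$, and for
$Y$ and $Z$ in one of these bundles the right hand side tends to zero as $t\to+\infty$, respectively $t\to-\infty$. In
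particular $i_X\eta=0$.

\begin{lemma}\label{l:pencil}
Let $\theta$ be admissible. Then $\theta-s\alpha$ is non-degenerate for all but finitely many $s\in\R$.
\end{lemma}
\begin{proof}
Let $A\colon D\to D$ be the recursion operator~\eqref{eq:A} of $\omega$ and $\eta=d\theta$. It is continuous, and it
commutes with $D\varphi_t$ because both forms are invariant. The coefficients of its characteristic polynomial are thus
continuous invariant functions. As there is a dense orbit, they are constant. The identity
$$
i_Y(\eta-s\omega) \ = \ i_{(A-s)Y}\,\omega
$$
shows that $\eta-s\omega$ is non-degenerate on $D$, at all points simultaneously, whenever $s$ is not a root of this
one polynomial.
\end{proof}

\begin{remark}
In the setting of geodesic flows the endomorphism $A$ was already used by Hamenst\"adt~\cite{Ham}. We shall never
differentiate $A$, and we do not need its kernel or its image to be integrable.
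\end{remark}

Let $\Gamma=\pi_1(N)$ act on the universal cover $\tN$ and on its sphere at infinity $\partial\tN$. Each $g\neq 1$ in $\Gamma$
has an axis, running from the repelling fixed point $g^-\in\partial\tN$ to the attracting fixed point $g^+$. The axis
modulo $g$ is a closed orbit $\gamma_g$ of the flow, possibly multiply covered. For an admissible $\theta$ we define the periods
and the symmetrized periods by
$$
\ell_\theta(g) \ = \ \int_{\gamma_g}\theta \ , \qquad L_\theta(g) \ = \ \ell_\theta(g)+\ell_\theta(g^{-1}) \ .
$$
Thus $\ell_\alpha(g)$ is the length of the closed geodesic, and $L_\alpha(g)=2\ell_\alpha(g)$.

\section{Stable leaves and a maximum principle}\label{s:max}

\subsection{The action function of two leaves}

We recall some standard facts about negative curvature; see~\cite{Ballmann,HI}. For $a\in\partial\tN$ and $p\in\tN$ let
$V_a(p)$ be the unit vector at $p$ pointing to $a$. It depends continuously on $(a,p)$, and $V_a(p)\neq V_b(p)$ for
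$a\neq b$. The vector field $V_a$ is $C^1$, and is orthogonal to the horospheres centered at $a$. As maps $\tN\to S\tN$,
the fields $V_a$ and $-V_a$ parametrize a weak stable and a weak unstable leaf respectively. The derivative $DV_a$ sends
$V_a(p)$ to $X$, and sends $V_a(p)^\perp$ isomorphically onto $E^s$. Thus $E^s$ contains no non-zero vertical vector, and
\begin{equation}\label{eq:U}
(\nabla V_a)(p) \ = \ U(V_a(p)) \ ,
\end{equation}
where $U(v)$ is an endomorphism depending continuously and $\Gamma$-equivariantly on $v\in S\tN$. By cocompactness $U$ is
bounded and uniformly continuous. In particular the maps $\pm V_a$ are Lipschitz, with a constant independent of $a$.

Now fix an admissible form $\theta$, lift it to $S\tN$, and set
$$
\theta_a \ = \ V_a^*\theta \ , \qquad \theta^-_a \ = \ (-V_a)^*\theta \ .
$$
These are uniformly bounded continuous one-forms on $\tN$. They depend continuously on $a$, and $g^*\theta_{ga}=\theta_a$ and
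$g^*\theta^-_{ga}=\theta^-_a$ for $g\in\Gamma$. Since $d\theta$ vanishes on the weak leaves, their integrals along a path depend
only on its endpoints. Along the geodesic $(z,a)$ from $z\in\partial\tN$ to $a$ we have $V_a=-V_z$, so $\theta_a$ and $\theta^-_z$
have the same restriction to this geodesic.

\begin{definition}
Let $o\in\tN$, and let $a$, $b$, $z$ be distinct points of $\partial\tN$. Choose $p$ on the geodesic $(z,a)$ and $q$ on the
geodesic $(z,b)$. The action function is
$$
H^o_{a,b}(z) \ = \ \int_o^p\theta_a \ + \ \int_p^q\theta^-_z \ + \ \int_q^o\theta_b \ .
$$
\end{definition}

By the preceding observation the value does not depend on $p$ and $q$. Taking for $p$ and $q$ the points nearest to $o$, we
see that it is continuous in the triple $(a,b,z)$. Directly from the definition we have
\begin{equation}\label{eq:sym}
H^o_{b,a} \ = \ -H^o_{a,b} \ , \qquad H^{go}_{ga,gb}(gz) \ = \ H^o_{a,b}(z) \ ,
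\end{equation}
\begin{equation}\label{eq:base}
H^{o'}_{a,b} \ = \ H^o_{a,b} \ + \ \int_{o'}^o\theta_a \ + \ \int_o^{o'}\theta_b \ .
\end{equation}
So the base point only affects an additive constant, and we usually omit it.

\begin{remark}
For $\theta=\alpha$ the differences $H_{a,b}(z)-H_{a,b}(z')$ are the symplectic cross-ratios of Otal~\cite{Otal}. The relation
between cross-ratios and periods in Lemma~\ref{l:drift} below is a version of his.
\end{remark}

\subsection{The maximum principle}

Two nearby disjoint Lagrangian submanifolds differ locally by the differential of a function without critical points. We
shall apply this familiar fact to two stable leaves, which come close together when we flow backwards. The function $H_{a,b}$
need not be differentiable, but it is a uniform limit of such generating functions.

\begin{proposition}\label{p:max}
Let $\theta$ be non-degenerate, and let $a\neq b$. For every non-empty compact set $K\subset\partial\tN\setminus\{a,b\}$, the maximum of
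$H_{a,b}$ on $K$ is attained on the frontier of $K$.
\end{proposition}
\begin{proof}
Put $\eta=d\theta$ and $\epsilon(p)=|V_a(p)-V_b(p)|>0$. On the open set where $\epsilon<1$ we define a $C^1$ family of unit vectors
$$
C(p,s) \ = \ \frac{(1-s)V_a(p)+sV_b(p)}{|(1-s)V_a(p)+sV_b(p)|} \ , \qquad s\in[0,1] \ .
$$
Then $c_p=C(p,\cdot)$ is the short arc from $V_a(p)$ to $V_b(p)$ in the fiber over $p$. Let
$$
F(p) \ = \ \int_o^p\theta_a \ + \ \int_{c_p}\theta \ + \ \int_p^o\theta_b \ .
$$
\begin{lemma}\label{l:crit}
The function $F$ is $C^1$. There is an $\epsilon_0>0$ such that, whenever $\epsilon(p)<\epsilon_0$, the differential of $F$ at $p$ does
not vanish on $V_a(p)^\perp$.
\end{lemma}
\begin{proof}
Apply Stokes's theorem to the restriction of $C$ to the product of a short path in $\tN$ with $[0,1]$. This shows that $F$ is $C^1$, with
\begin{equation}\label{eq:dF}
dF(Y) \ = \ \int_0^1\eta\big(D_pC(Y),\partial_sC\big)\,ds \ .
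\end{equation}
We split the tangent spaces of $S\tN$ into horizontal and vertical parts, both viewed inside $T_p\tN$. In what follows $o(1)$
denotes a quantity tending to zero with $\epsilon=\epsilon(p)$, uniformly in $p$ and $s$.

The vector $\partial_sC$ is vertical and equals $\epsilon\,(e+o(1))$, where $e$ is the unit tangent vector of the arc $c_p$ at $V_a(p)$.
The horizontal part of $D_pC(Y)$ is $Y$, and its vertical part is $\nabla_YC$. By~\eqref{eq:U} and the uniform continuity of $U$ we
have $\nabla_YV_b=\nabla_YV_a+o(1)|Y|$. As $\nabla_YV_a$ is bounded and orthogonal to $V_a$, it follows that
$\nabla_YC=\nabla_YV_a+o(1)|Y|$. Finally $\eta$ is bounded and uniformly continuous. So~\eqref{eq:dF} becomes
\begin{equation}\label{eq:est}
dF(Y) \ = \ \epsilon\,\Big(\eta\big(DV_a(Y),e\big)+o(1)|Y|\Big) \ .
\end{equation}

The subspace $E^s\subset D$ is isotropic for $\eta$ and has half the dimension of $D$. Since $\eta$ is non-degenerate on $D$, it is
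its own $\eta$-orthogonal. A vertical unit vector $e$ lies in $D$ and not in $E^s$, so the functional $\eta(\cdot,e)$ does not vanish on
$E^s$. The vertical unit vectors of $SN$ form a compact set, so the norm of this functional on $E^s$ has a uniform lower bound $\kappa>0$.
Now $DV_a$ maps $V_a(p)^\perp$ onto $E^s$ and does not decrease lengths. Hence there is a unit vector $Y\in V_a(p)^\perp$ with
$|\eta(DV_a(Y),e)|\geq\kappa$. By~\eqref{eq:est}, $dF(Y)\neq 0$ if $\epsilon$ is small enough.
\end{proof}

Let $\Sigma_T$ be the horospheres centered at $a$, parametrized by distance in such a way that they move away from $a$ as $T$ increases.
For $z\neq a$ let $p_T(z)$ be the point where the geodesic $(z,a)$ meets $\Sigma_T$. The map
$p_T\colon\partial\tN\setminus\{a\}\to\Sigma_T$ is a homeomorphism. For $z\in K$ let $q_T(z)$ be the point of the geodesic $(z,b)$
nearest to $p_T(z)$, and let $\delta_T(z)$ be the distance between these two points. The two geodesics are asymptotic at $z$, so
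$\delta_T(z)\to 0$ as $T\to\infty$. The function $\delta_T(z)$ is convex in $T$, hence non-increasing, and it is continuous in $z$.
By Dini's theorem the convergence is uniform on $K$.

Write $p=p_T(z)$ and $q=q_T(z)$. We have $V_a(p)=-V_z(p)$ and $V_b(q)=-V_z(q)$. Since $-V_z$ and $V_b$ are uniformly Lipschitz, the
vectors $V_a(p)$ and $V_b(p)$ are both within distance $O(\delta_T(z))$ of $V_b(q)$. Thus $\epsilon(p_T(z))\to 0$ uniformly on $K$. Moreover
$$
H_{a,b}(z)-F(p) \ = \ \int_p^q\theta^-_z \ + \ \int_q^p\theta_b \ - \ \int_{c_p}\theta \ ,
$$
and each term is the integral of a bounded form over a path whose length tends to zero. So $F\circ p_T$ converges to $H_{a,b}$
uniformly on $K$.

Suppose that the maximum of $H_{a,b}$ on $K$ were strictly larger than its maximum on the frontier. For large $T$ the same would be
true of $F\circ p_T$. Then the restriction of $F$ to $\Sigma_T$ would have a local maximum at a point $p\in p_T(K)$ with
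$\epsilon(p)<\epsilon_0$. As $T_p\Sigma_T=V_a(p)^\perp$, this contradicts Lemma~\ref{l:crit}.
\end{proof}

\subsection{The action function near a periodic point}

The behavior of $H_{a,b}$ at its punctures is governed by the symmetrized periods. Non-degeneracy plays no role here.

\begin{lemma}\label{l:drift}
Let $\theta$ be admissible, let $g\in\Gamma\setminus\{1\}$, and let $a=g^+\neq b$. As $z\to a$, the function $H_{a,b}(z)$ tends to
$+\infty$ if $L_\theta(g)>0$, and to $-\infty$ if $L_\theta(g)<0$.
\end{lemma}
\begin{proof}
We take the base point $o$ on the axis of $g$, so that
$$
\int_o^{go}\theta_{g^+} \ = \ \ell_\theta(g) \ , \qquad \int_{go}^o\theta_{g^-} \ = \ \ell_\theta(g^{-1}) \ .
$$
Choose a compact set $Q\subset\partial\tN\setminus\{g^+,g^-\}$ whose translates under the powers of $g$ cover
$\partial\tN\setminus\{g^+,g^-\}$. For $y\in Q$ and large $k$, equations~\eqref{eq:sym} and~\eqref{eq:base} give
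$$
H^o_{a,b}(g^ky) \ = \ H^{g^{-k}o}_{a,\,g^{-k}b}(y)
\ = \ H^o_{a,\,g^{-k}b}(y) \ + \ \int_{g^{-k}o}^o\theta_a \ + \ \int_o^{g^{-k}o}\theta_{g^{-k}b} \ .
$$
Since $b\neq g^+$, the points $g^{-k}b$ converge to $g^-$. By continuity of the action function the first term on the right is therefore
bounded, uniformly in $y\in Q$. The second term equals $k\,\ell_\theta(g)$. By equivariance the third term is
$$
\int_{g^ko}^o\theta_b \ = \ \sum_{j=0}^{k-1}\int_{g^{j+1}o}^{g^jo}\theta_b \ = \ \sum_{j=0}^{k-1}\int_{go}^o\theta_{g^{-j}b} \ ,
$$
and the summands converge to $\ell_\theta(g^{-1})$ as $j\to\infty$. Altogether
$$
H^o_{a,b}(g^ky) \ = \ k\,L_\theta(g)+o(k) \ ,
$$
uniformly in $y\in Q$. If $z=g^ky$ with $y\in Q$ tends to $a$, then $k\to+\infty$, and the claim follows.
\end{proof}

\section{Uniqueness of the invariant symplectic form}\label{s:unique}

We now play the last two sections against each other.

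\begin{theorem}\label{t:periods}
For every admissible one-form $\theta$ there is a constant $c$ such that
$$
\ell_\theta(g)+\ell_\theta(g^{-1}) \ = \ 2c\,\ell_\alpha(g) \qquad \text{for all } g\in\Gamma\setminus\{1\} \ .
$$
\end{theorem}
\begin{proof}
Suppose not. Then there are $g,h\in\Gamma\setminus\{1\}$ with $L_\theta(g)/L_\alpha(g)<L_\theta(h)/L_\alpha(h)$. By
Lemma~\ref{l:pencil} we can choose $s$ strictly between these two ratios in such a way that $\theta'=\theta-s\alpha$ is
non-degenerate. We then have
$$
L_{\theta'}(g) \ < \ 0 \ < \ L_{\theta'}(h) \ .
$$
The points $a=g^+$ and $b=h^+$ are distinct. Otherwise $g$ and $h$ would be powers of the same element, and the two ratios would be equal.

Consider the action function $H_{a,b}$ of $\theta'$. By Lemma~\ref{l:drift} it tends to $-\infty$ at $a$. By the same Lemma $H_{b,a}$
tends to $+\infty$ at $b$, so that $H_{a,b}=-H_{b,a}$ tends to $-\infty$ at $b$ as well. As $\partial\tN$ is compact, $H_{a,b}$ has a
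maximum $m$, and $K=\{H_{a,b}\geq m-1\}$ is a compact subset of $\partial\tN\setminus\{a,b\}$. On its frontier $H_{a,b}=m-1$.
This contradicts Proposition~\ref{p:max}.
\end{proof}

To pass from periods to forms we use the theorem of Liv\v{s}ic~\cite{Livsic}. It says that if a H\"older function has integral zero over
all closed orbits of a transitive Anosov flow, then it is the derivative along the flow of a H\"older function. The following consequence
is standard, but we include the proof because our forms are only continuous.

\begin{lemma}\label{l:Livsic}
An admissible form all of whose periods vanish is the differential of a $C^1$ function.
\end{lemma}
\begin{proof}
Let $G$ be the Green operator of the Hodge Laplacian on $SN$. Write $\theta=\theta_1+du_1$, where $\theta_1$ is the sum of $d^*G\,d\theta$ and
the harmonic part of $\theta$. Since $d\theta$ is bounded, elliptic regularity gives $G\,d\theta\in W^{2,p}$ for all $p<\infty$, so $\theta_1$
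is H\"older. Then $du_1$ is continuous and $u_1$ is $C^1$. We may thus assume that $\theta$ is H\"older.

By the Liv\v{s}ic theorem there is a continuous function $u$ such that
\begin{equation}\label{eq:u}
\int_c\theta \ = \ u(c(1))-u(c(0))
\end{equation}
for all orbit segments $c$. If $c$ is an arc in a strong stable leaf, then the difference of the two sides of~\eqref{eq:u} is the same for
$c$ and for $\varphi_t\circ c$, because $d\theta$ vanishes on the weak stable leaf. It tends to zero as $t\to\infty$. So~\eqref{eq:u}
holds for stable arcs, and similarly for unstable arcs. By the local product structure, two points $v$ and $v'$ at a small distance $r$ are
joined by a stable arc, an unstable arc and an orbit segment, of total length $O(r)$. Working in a chart and using the continuity of $\theta$,
we find $u(v')-u(v)=\theta_v(v'-v)+o(r)$. Thus $u$ is differentiable and $du=\theta$.
\end{proof}

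\begin{theorem}\label{t:unique}
Let $\theta$ be an admissible one-form with $\ell_\theta(g)=\ell_\theta(g^{-1})$ for all $g\in\Gamma\setminus\{1\}$. Then
$\theta=c\,\alpha+du$ for a constant $c$ and a $C^1$ function $u$.
\end{theorem}
\begin{proof}
With $c$ as in Theorem~\ref{t:periods}, all periods of $\theta-c\,\alpha$ vanish, and Lemma~\ref{l:Livsic} applies.
\end{proof}

\begin{corollary}\label{c:odd}
Let $\eta$ be a continuous exact two-form on $SN$ which is invariant under the geodesic flow and satisfies $\iota^*\eta=-\eta$. Then $\eta$
is a constant multiple of $\omega$. If $n\geq 4$, it is enough to assume that $\eta$ is closed instead of exact.
\end{corollary}
\begin{proof}
The form $d^*G\eta$ is a continuous primitive of $\eta$. Subtracting its pullback by $\iota$ and dividing by two, we obtain an admissible
primitive $\theta$ with $\iota^*\theta=-\theta$. The orbit $\gamma_{g^{-1}}$ is $\iota\circ\gamma_g$ traversed backwards, so
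$\ell_\theta(g^{-1})=\ell_\theta(g)$, and Theorem~\ref{t:unique} gives $\eta=c\,\omega$.

If $n\geq 4$, then $H^2(SN;\R)=H^2(N;\R)$ by the Gysin sequence. So $\iota$ acts trivially on this group, and a closed form with
$\iota^*\eta=-\eta$ is exact.
\end{proof}

\begin{example}
In dimension three exactness cannot be dropped. The space of oriented geodesics of hyperbolic three-space is the complement of the diagonal
in $\bC P^1\times\bC P^1$. It carries the holomorphic symplectic form $dz\wedge dw/(z-w)^2$, which is invariant under $PSL_2(\bC)$ and changes
sign when $z$ and $w$ are interchanged. Its real and imaginary parts give two linearly independent closed invariant forms with $\iota^*\eta=-\eta$
on the unit tangent bundle of any oriented hyperbolic three-manifold. Their recursion operator satisfies $A^2=-Id$, which is one of the two
basic cases of~\cite{BK}.
\end{example}

\section{Orbit equivalences and time changes}\label{s:orbit}

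\subsection{Orbit equivalences}

A $C^r$ orbit equivalence between two flows is a $C^r$ diffeomorphism that maps the orbits of one onto the orbits of the other, with no
condition on their parametrizations. Our main result is:

\begin{theorem}\label{t:orbit}
Let $N$ be a closed negatively curved manifold of dimension at least three, and let $N'$ be any closed Riemannian manifold. Suppose that
their geodesic flows $\varphi_t$ and $\varphi'_t$ are $C^r$ orbit equivalent, for some $1\leq r\leq\infty$. Then there are a constant $c>0$
and a $C^r$ diffeomorphism $\Psi\colon SN\to SN'$ such that
$$
\Psi^*\alpha' \ = \ c\,\alpha \qquad\text{and}\qquad \Psi\circ\varphi_t \ = \ \varphi'_{ct}\circ\Psi \ .
$$
If the given equivalence preserves the direction of the orbits, then $\Psi$ differs from it only by a displacement along the orbits. In
particular, the marked length spectra of $N$ and $N'$ are proportional.
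\end{theorem}
\begin{proof}
Let $\Phi\colon SN\to SN'$ be the orbit equivalence. Composing with the flip if necessary, we may assume that $D\Phi(X)$ is a positive
multiple of the generator $X'$ of $\varphi'_t$. The form $\theta=\Phi^*\alpha'$ is of class $C^{r-1}$, and its differential is the continuous
form $\Phi^*d\alpha'$, which is annihilated by $X$. So $\theta$ is admissible, and $\ell_\theta(g)$ is the length of the closed geodesic
$\Phi(\gamma_g)$ of $N'$.

We check that the periods are symmetric. As $n\geq 3$, the projections $SN\to N$ and $SN'\to N'$ induce isomorphisms of fundamental groups.
Each non-trivial free homotopy class of loops in $SN$ contains exactly one closed orbit, multiple covers being allowed. By means of $\Phi$,
the same is true in $SN'$. The reverse of the geodesic $\Phi(\gamma_g)$ is a closed orbit in the inverse class, so it is
$\Phi(\gamma_{g^{-1}})$. A geodesic and its reverse have the same length, and therefore $\ell_\theta(g)=\ell_\theta(g^{-1})$.

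By Theorem~\ref{t:unique} we have $\Phi^*\alpha'=c\,\alpha+du$. Here $c>0$ because the periods of $\theta$ are positive, and $u$ is $C^r$
because $du$ is $C^{r-1}$. Define
$$
\Psi(v) \ = \ \varphi'_{-u(v)}\big(\Phi(v)\big) \ .
$$
Since $\varphi'_t$ preserves $\alpha'$ and $\alpha'(X')=1$, we have $\Psi^*\alpha'=\Phi^*\alpha'-du=c\,\alpha$, and then also
$\Psi^*d\alpha'=c\,d\alpha$. Thus $\Psi$ pulls back the contact volume form to a volume form, and is a covering map. Being homotopic to
$\Phi$, it is a diffeomorphism. Finally $D\Psi(X)$ lies in the kernel of $d\alpha'$, and $\alpha'$ takes the value $c$ on it. So
$D\Psi(X)=c\,X'$.
\end{proof}

\begin{remark}
The same proof applies if $N'$ carries a reversible Finsler metric, with $\alpha'$ its Hilbert form.
\end{remark}

Theorem~\ref{t:orbit} converts every rigidity theorem for the marked length spectrum into one for the orbit foliation alone. For example,
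Guillarmou and Lefeuvre~\cite[Theorem~1]{GL} proved that a smooth negatively curved metric $g_0$ on $N$ has a $C^k$ neighborhood, for
$k>\frac32 n+8$, in which every smooth metric with the same marked length spectrum as $g_0$ is isometric to $g_0$. We obtain:

\begin{corollary}
Let $g_0$ be a negatively curved metric on $N$, and let $k>\frac32 n+8$. If a smooth metric $g_1$ is sufficiently $C^k$-close to $g_0$, and the
two geodesic flows admit a $C^1$ orbit equivalence homotopic to the radial identification of the unit tangent bundles, then $g_1$ is
isometric to a constant multiple of $g_0$.
\end{corollary}
\begin{proof}
By Theorem~\ref{t:orbit} the metric $c^{-2}g_1$ has the same marked length spectrum as $g_0$. Since $g_1$ is close to $g_0$, the constant $c$
is close to $1$. So $c^{-2}g_1$ is $C^k$-close to $g_0$, and the result of~\cite{GL} applies.
\end{proof}

In other words, the homeomorphism provided by structural stability can be chosen to be a $C^1$ diffeomorphism only for trivial
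perturbations of the metric.

\subsection{Time changes}

For a smooth positive function $\tau$ on $SN$, the flow of $X/\tau$ is again Anosov. The sum $D_\tau$ of its strong stable and unstable
bundles is in general only H\"older.

\begin{corollary}
Suppose that $\tau\circ\iota=\tau$ and that $D_\tau$ is of class $C^1$. Then $\tau=c+X(u)$ for a constant $c$ and a $C^1$ function $u$. This
holds in particular if $X/\tau$ is the Reeb field of a smooth contact form.
\end{corollary}
\begin{proof}
Let $\theta$ be the $C^1$ one-form with kernel $D_\tau$ and $\theta(X)=\tau$. It is invariant under the flow of $X/\tau$ and takes the value
$1$ on this field, so $i_Xd\theta=0$. Its periods are the integrals of $\tau$ over the closed geodesics, which do not depend on the direction.
Now apply Theorem~\ref{t:unique} and evaluate on $X$. For a Reeb field, $D_\tau$ is the contact distribution.
\end{proof}

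\subsection{Final comments and remarks}

An invariant exact two-form $\eta$ is the sum of a part that changes sign under the flip and a part that is preserved by it.
Corollary~\ref{c:odd} determines the first part for every negatively curved metric. We have not shown that the second part vanishes,
although this is known when the Anosov splitting is $C^1$, by~\cite{Ham}. If $\iota^*\theta=\theta$, then all symmetrized periods are zero,
and Lemma~\ref{l:drift} gives no information.

The recursion operator does restrict this remaining case. Put $m=n-1$ and $\eta=d\theta$. As in Lemma~\ref{l:pencil}, we have
$\eta^j\wedge\omega^{m-j}=\sigma_j\,\omega^m$ with constants $\sigma_j$, and Stokes's theorem gives
$$
\sigma_j\int_{SN}\alpha\wedge\omega^m \ = \ \sigma_{j-1}\int_{SN}\theta\wedge\omega^m \qquad (1\leq j\leq m) \ .
$$
When $\iota^*\theta=\theta$, the function $\theta(X)$ is odd, so the integral on the right vanishes. Then $(\eta-s\omega)^m=(-s)^m\omega^m$ for
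all $s$, and $A$ is nilpotent. Whether a non-zero nilpotent recursion operator can occur here remains open.

Finally, our argument depends on the fact that the stable leaves are compactified by a single point, at which the action function can be
controlled by one closed geodesic. We know of no substitute for this for Anosov diffeomorphisms, and the conjecture of~\cite{GRH} for
Anosov symplectomorphisms is not settled by our method.

\end{document}
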